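\documentclass{amsproc}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[hmargin=3cm,vmargin=3.5cm]{geometry}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\kk}{\mathbf k}
\newcommand{\tr}{\mathsf{tr}}
\newcommand{\per}{\mathsf{per}}
\newcommand{\diag}{\mathsf{diag}}
\newcommand{\mcO}{\mathcal O}
\newcommand{\mcK}{\mathcal K}
\newcommand{\alphai}{\alpha_{\mathsf I}}
\newcommand{\alphac}{\alpha_{\circ}}

\title[One-dimensional theories with defects: the positive case]{One-dimensional topological theories with defects: the positive case}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
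A one-dimensional TQFT with defects assigns a matrix to each letter of an alphabet. It is a nondeterministic automaton when these matrices are nonnegative. We determine which TQFTs over $\Z$ or $\R$ take the same values on decorated circles as a primitive automaton, and we treat decorated intervals as well. Apart from a uniform Perron condition, all obstructions come from powers of single words. This extends the spectral theorems of Boyle--Handelman and Kim--Ormes--Roush from one matrix to any finite set of noncommuting matrices. We also describe the characters of free monoids afforded by matrices with positive entries.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A one-dimensional topological theory with defects is given by two functions, $\alphai$ on words and $\alphac$ on circular words. They evaluate intervals and circles decorated by letters of an alphabet $\Sigma$, and the universal construction~\cite{BHMV,Kh} turns them into a monoidal category. Im and Khovanov~\cite{IK2} analyze this category over a field and discuss when the theory can be embedded into a TQFT. A TQFT assigns a matrix to each letter and evaluates a circle to the trace of a product of these matrices. Over the Boolean semiring such TQFTs are nondeterministic automata~\cite{GIKKL}, see also~\cite{IK1}.

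Counting the paths in an automaton gives a TQFT over $\Z$ with nonnegative matrices. One would like to know which linear theories arise in this way, that is, when the signs can be removed from a theory without changing its values. For one letter this is the inverse problem of Perron--Frobenius theory, which asks for the nonzero spectra of nonnegative matrices. It reduces to primitive matrices, for which it was solved by Boyle and Handelman~\cite{BH1} over $\R$ and by Kim, Ormes and Roush~\cite{KOR} over $\Z$. With several letters these theorems apply to each word separately, but the resulting matrices have different sizes and no relation to one another.

\vspace{0.1in}

This paper solves the problem for primitive automata over any finite alphabet. Theorem~\ref{thm_main} says that the circle evaluation of a linear TQFT comes from a primitive automaton if and only if
\begin{itemize}
\item every word has a positive leading eigenvalue, with a spectral gap exponential in the length of the word,
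\item the leading eigenvalue is multiplicative under concatenation, up to a bounded factor,
\item the powers of every word satisfy the one-letter trace inequalities.
\end{itemize}
The theorem also says when the same automaton can realize an interval evaluation that is nonzero on all long words. The second condition is automatic for one letter and cannot be dropped for two. Theorem~\ref{thm_pos} is the corresponding statement for matrices with positive entries.

Section~\ref{sec_setup} contains the statement, the necessity of the conditions, and a refinement of the one-letter theorems. In Section~\ref{sec_many} we cut words into blocks by a local rule. Long blocks give positive matrices, and periodic stretches are handled by the one-letter case. Section~\ref{sec_pos} deals with positive entries.

The cutting rule is Krieger's marker lemma~\cite{Kr}, and the separate treatment of periodic stretches follows the embedding and factor theorems of symbolic dynamics~\cite{Kr,Bo}. Our first two conditions are a form of domination~\cite{BG,KP} that allows singular matrices.

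\section{One-dimensional TQFTs with defects and automata}\label{sec_setup}

Throughout, $\kk$ is $\Z$ or $\R$, and $\kk_+$ is its set of nonnegative elements. Inequalities between matrices are entrywise, so $M>0$ means that all entries are positive. We write $F\asymp G$ if $F/G$ lies between two positive constants.

\subsection{Linear theories and primitive automata}

Let $\Sigma$ be a finite nonempty alphabet. A \emph{TQFT with defects} over $\kk$ consists of $d\times d$ matrices $A_a$, $a\in\Sigma$, a row vector $p$ and a column vector $q$, all over $\kk$. For a word $\omega=a_1\cdots a_n$ put $|\omega|=n$ and $A_\omega=A_{a_1}\cdots A_{a_n}$. The evaluations are
\[
\alphai(\omega)=pA_\omega q,\qquad \alphac(\omega)=\tr A_\omega .
\]
We consider $\alphac$ on \emph{nonempty} words only. The undecorated circle records the size $d$, which is allowed to change, as it is in~\cite{BH1,KOR}.

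An \emph{automaton} is a TQFT with all entries in $\kk_+$. We view it as a graph with labelled weighted edges. Then $\alphai(\omega)$ is the total weight of accepting paths labelled $\omega$, and $\alphac(\omega)$ is that of closed paths. A word is \emph{accepted} if $\alphai(\omega)>0$.

A nonnegative square matrix is \emph{primitive} if some power of it is positive. Call an automaton $(B_a)$ \emph{primitive} if, for every nonempty $\omega$, the restriction of $B_\omega$ to the vertices lying on closed paths of $B_\omega$ is a nonempty primitive matrix. For one letter this is a primitive matrix together with some transient states.

The nonzero eigenvalues of $A_\omega$ are determined by the numbers $\alphac(\omega^k)$. Hence the following conditions, in which all words are nonempty, depend only on $\alphac$.
\begin{itemize}
\item[(P1)] There is $\theta\in(0,1)$ such that every $A_\omega$ has an eigenvalue $\lambda(\omega)>0$ and its remaining eigenvalues, counted with multiplicity, have modulus at most $\theta^{|\omega|}\lambda(\omega)$.
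\item[(P2)] $\lambda(uv)\asymp\lambda(u)\lambda(v)$, uniformly in $u$ and $v$.
\item[(T)] If $\kk=\Z$, then $\sum_{j\mid k}\mu(k/j)\,\alphac(\omega^j)\ge0$ for all $\omega$ and $k\ge1$, where $\mu$ is the M\"obius function. If $\kk=\R$, then $\alphac(\omega)\ge0$ for all $\omega$, and $\alphac(\omega)>0$ implies $\alphac(\omega^k)>0$ for all $k\ge1$.
\end{itemize}

\begin{theorem}\label{thm_main}
Let $(\alphai,\alphac)$ be the evaluation of a TQFT with defects over $\kk$.
\begin{itemize}
\item[(a)] $\alphac$ is the circle evaluation of a primitive automaton over $\kk$ if and only if (P1), (P2) and (T) hold.
\item[(b)] $(\alphai,\alphac)$ is the evaluation of a primitive automaton over $\kk$ accepting all but finitely many words if and only if, in addition, $\alphai\ge0$ and there is $c>0$ with $\alphai(\omega)\ge c\lambda(\omega)$ for all but finitely many $\omega$.
\end{itemize}
\end{theorem}

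We use the one-letter case of (a), which is the following result.

\begin{theorem}[\cite{BH1} for $\R$, \cite{KOR} for $\Z$]\label{thm_one}
Let $A$ be a square matrix over $\kk$ with a simple positive eigenvalue that exceeds the moduli of all other eigenvalues. If the traces of its powers satisfy (T), then some primitive matrix over $\kk_+$ has the same nonzero eigenvalues as $A$, with multiplicities.
\end{theorem}

\begin{example}
Condition (P2) cannot be omitted, even if non-primitive automata are allowed. Take
\[
A_a=\diag\left(20,\ 5,\ \begin{pmatrix}3&-4\\4&3\end{pmatrix}\right),\qquad A_b=(0,1,1,0)^{T}(0,2,1,0).
\]
Then $\alphac(a^nb)=2\cdot5^n+\mathrm{Re}\,(3+4i)^n>0$. If $\omega$ contains $b$, then $A_\omega$ has rank one and its trace is a product of such integers. It follows that (P1) and (T) hold. However, for nonnegative matrices the dominant characteristic roots of the sequence $\tr(B_a^nB_b)$ differ by roots of unity, by Berstel's theorem~\cite[Chapter 8]{BR}. Since $(3+4i)/5$ is not a root of unity, no automaton has this circle evaluation.
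\end{example}

\subsection{Necessity of the conditions}\label{subsec_nec}

Call a nonnegative matrix \emph{rectangular} if its support has the form $I\times J$. The arguments of this subsection are classical, compare~\cite{Wo,Ka}.

\begin{lemma}\label{lem_rect}
Given a finite set of rectangular $d\times d$ matrices, there are $C>0$ and $\tau\in(0,1)$ with the following property. If $M$ is a product of $k\ge1$ of them, then its nonzero entries are within a factor $C$ of each other, and $\|\Lambda^2M\|\le C\tau^k\|M\|^2$.
\end{lemma}

\begin{proof}
Each given matrix lies between two positive multiples of the indicator matrix of its support, and that matrix has rank at most one. Applying this to the first and last factors gives the first claim.

Let $\per(M)$ be the matrix of $2\times2$ permanents of $M$. For nonnegative matrices, expansion shows that $\per(M)\per(M')\le\per(MM')$. In a rectangular matrix the two terms of a $2\times2$ minor are both zero or both positive. So there is $\tau<1$ with $|\Lambda^2M|\le\tau\,\per(M)$ entrywise for all the given matrices, and $|\Lambda^2M|\le\tau^k\per(M)$ for a product of $k$ of them.
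\end{proof}

Let $(B_a)$ be a primitive automaton. The supports of the $B_\omega$ form a finite semigroup of relations. By Ramsey's theorem there is $\ell$ such that every word of length at least $\ell$ has a nonempty factor whose support $e$ is idempotent. A pair in $e$ is joined by arbitrarily long $e$-paths, hence through a vertex on a cycle. By primitivity and transitivity, any two vertices on cycles are related by $e$. So $e$ is a rectangle, and $B_\omega$ is rectangular whenever $|\omega|\ge\ell$.

Cut long words into blocks with lengths in $[\ell,2\ell)$ and apply Lemma~\ref{lem_rect}. The nonzero entries of $B_\omega$ are then comparable to $\|B_\omega\|$, uniformly in $\omega$. No $B_{uv}$ is zero, so $\|B_{uv}\|\asymp\|B_u\|\,\|B_v\|$. Taking powers shows that the spectral radius $\lambda(\omega)$, which is an eigenvalue, is comparable to $\|B_\omega\|$. This gives (P2), and $\alphai(\omega)\asymp\lambda(\omega)$ for accepted words. The spectral radius of $\Lambda^2B_\omega$ is at most $\tau^{|\omega|/2\ell}\lambda(\omega)^2$, which gives (P1).

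Condition (T) is clear over $\R$. Over $\Z$ the sum in (T) counts closed paths of least period $k$ in the graph of $B_\omega$. This proves necessity in Theorem~\ref{thm_main}.

\subsection{One-variable case}

To pass into and out of a periodic stretch of a word we need more than equality of spectra. Square matrices $A,C$ are \emph{shift equivalent} over $\kk$ if there are $\ell\ge1$ and matrices $P,Q$ over $\kk$ with
\begin{equation}\label{eq_se}
AP=PC,\qquad QA=CQ,\qquad PQ=A^\ell,\qquad QP=C^\ell .
\end{equation}
This holds exactly when $1-tA$ and $1-tC$ have isomorphic cokernels over $\kk[t,t^{-1}]$, these cokernels being the direct limits of $A$ and $C$; see~\cite[Section 7.5]{LM} and~\cite{BH2}.

\begin{prop}\label{prop_se}
A matrix $A$ as in Theorem~\ref{thm_one} is shift equivalent over $\kk$ to a primitive matrix over $\kk_+$.
\end{prop}

This is the shift equivalence form of the generalized spectral conjecture of Boyle and Handelman for our two rings, see~\cite{BH2,BS}. We need it as an auxiliary statement and derive it from Theorem~\ref{thm_one}. Polynomial matrices and the truncation at the end of the proof come from~\cite{KOR}. The rounding in Lemma~\ref{lem_euclid} is a device from Harbater's study of arithmetic power series~\cite{Ha}.

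Let $A$ have size $d$ and leading eigenvalue $\lambda$, and put $f(t)=\det(1-tA)$. If $\kk=\Z$ and $\lambda=1$, the other eigenvalues vanish, $A^d$ is an idempotent of rank one, and $A$ is shift equivalent to $(1)$. So assume $\lambda>1$ when $\kk=\Z$.

Choose $\rho>1/\lambda$ such that $1/\lambda$ is the only zero of $f$ in $|t|\le\rho$, with $\rho<1$ when $\kk=\Z$. Let $\mcO$ be the ring of power series over $\kk$ with radius of convergence greater than $\rho$, with norm $\|h\|=\sum|h_k|\rho^k$. An \emph{elementary} matrix differs from the identity in one off-diagonal entry.

\begin{lemma}\label{lem_euclid}
A square matrix over $\mcO$ with determinant $f$ can be reduced to $\diag(f,1,\dots,1)$ by left and right multiplications by elementary matrices over $\mcO$.
\end{lemma}

\begin{proof}
Call $g\in\mcO$ \emph{normal} if $g(0)$ is a unit of $\kk$, and let $\nu(g)$ be its number of zeros in $|t|\le\rho$. We claim that if $g$ is normal and $h\in\mcO\setminus g\mcO$, then $h+g\mcO$ contains a normal $h'$ with $\nu(h')<\nu(g)$.

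Let $\mcO_\R$ be the analogous ring of real series. Since $g$ is normal, $g\mcO_\R\cap\mcO=g\mcO$. In the finite-dimensional algebra $\mcO_\R/(g)$ the element $h$ equals a nonzero real polynomial of degree less than $\nu(g)$. In this algebra $t$ is invertible, and for small $\epsilon\ne0$ the element $t/(t-\epsilon)$ is close to $1$, so it is an exponential. Hence $h\equiv re^s$ for real polynomials $r,s$ with $r(0)\ne0$ and $\deg r<\nu(g)$. Put
\[
h'=r\exp(s+gu),\qquad u=\sum_{j\ge0}u_jt^j .
\]
For $\kk=\R$ take $u=0$. For $\kk=\Z$ choose $u_0$ so that $h'(0)=\pm1$. For $j\ge1$ the coefficient of $t^j$ in $h'$ is $\pm u_j$ plus a function of $u_0,\dots,u_{j-1}$, so a suitable $u_j\in[0,1)$ makes it an integer. As $\rho<1$, we have $u\in\mcO_\R$, and the claim follows.

Now take any matrix with normal determinant. Constant elementary operations produce a normal entry. Among all normal entries of all matrices obtainable by elementary operations, choose one with minimal $\nu$. By the claim it divides its row and column, which can therefore be cleared. By induction the matrix can be made diagonal. If the determinant is $f$, all diagonal entries but one are units of $\mcO$. It remains to recall that $\diag(v,v^{-1})$ is a product of elementary matrices for any unit $v$.
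\end{proof}

A square matrix $F$ over $t\kk_+[t]$ defines a weighted graph: a term $ct^k$ in position $(i,j)$ gives a new path of length $k$ from $i$ to $j$, with one edge of weight $c$ and the others of weight $1$. Let $F^\sharp$ be the adjacency matrix. Eliminating the new vertices shows that $1-F$ and $1-tF^\sharp$ have the same determinant and cokernel, and that $(1-F)^{-1}$ is a corner of $(1-tF^\sharp)^{-1}$. If the graph is strongly connected and $\det(1-F)=f$, then $F^\sharp$ is primitive, since it has only one eigenvalue of maximal modulus.

\begin{lemma}\label{lem_reserve}
There are matrices $F,G$ over $t\kk_+[t]$, of size at least $d$, such that $\det(1-F)=f$, the difference $F-G$ has nonnegative coefficients and no zero row, and $G^\sharp$ is primitive with spectral radius $\gamma>1/\rho$.
\end{lemma}

\begin{proof}
Let $B$ be the primitive matrix given by Theorem~\ref{thm_one}. For $\kk=\R$, tensor $B$ with the $d\times d$ matrix with all entries $1/d$, and take $F=tB$, $G=(1-\epsilon)F$.

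Let $\kk=\Z$. Given a distinguished last vertex, column operations show that the replacement
\begin{equation}\label{eq_move}
t\begin{pmatrix}C&u\\v&\beta\end{pmatrix}\ \longmapsto\
\begin{pmatrix}tC&t^{k+1}C^ku\\ tv&t\beta+\sum_{j<k}t^{j+2}vC^ju\end{pmatrix}
\end{equation}
preserves $\det(1-\,\cdot\,)$.

We first arrange that $B$ has size greater than $d$ and an entry at least $2$. Choose two distinct closed paths at one vertex, of the same length $\ell$, with $2^{1/\ell}<\lambda$. For large $k$ their concatenations miss some path of length $k$. Pass to the graph whose vertices are paths of length $k$, which is primitive and has the same nonzero spectrum, and distinguish the missed path. Then $C$ has spectral radius greater than $1$, so $vC^ju\ge2$ for some $j\ge d$. Apply \eqref{eq_move} with an exponent larger than $j$. Every cycle of $C$ can still be reached from the last vertex and can still reach it. So the strongly connected component of that vertex contains all cycles, and its graph is as required.

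Write the new $B$ as $C+e_ie_l^T$, where $C$ has the same support as $B$. The matrix
\[
\begin{pmatrix}1\\e_l^T\end{pmatrix}\begin{pmatrix}C&e_i\end{pmatrix}=\begin{pmatrix}C&e_i\\e_l^TC&e_l^Te_i\end{pmatrix}
\]
has the same nonzero spectrum as $B$, and now $C$ is primitive with spectral radius greater than $1$. Let $F$ be obtained from it by \eqref{eq_move}. Given $K\ge2$, for large $k$ the graph of $F$ is strongly connected and every row of $F$ has a coefficient at least $K$. Lower one such coefficient in each row by $1$ to get $G$. Then $G^\sharp\ge(1-1/K)F^\sharp$, which suffices for large $K$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop_se}]
Pad $A$ with zeros to the size of $F$. By Lemma~\ref{lem_euclid}, $1-F=E(1-tA)E'$, where $E,E'$ are products of elementary matrices over $\mcO$. Truncate each elementary factor at degree $n$. This gives a polynomial matrix
\[
N=1-F+\Delta
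\]
with the same cokernel and determinant as $1-tA$. Here $\Delta$ is divisible by $t^{n+1}$, and $\|\Delta\|\to0$ as $n\to\infty$. Write
\[
N=(1-L)(1-G),\qquad L=(F-G-\Delta)(1-G)^{-1}.
\]
The coefficients of $(F-G)(1-G)^{-1}$ are nonnegative, and in large degree $k$ they are at least $c\gamma^k$ in every entry, for some $c>0$. Those of $\Delta(1-G)^{-1}$ vanish for $k\le n$ and are $O(\|\Delta\|\gamma^k)$, because $1/\gamma<\rho$. Fix $n$ so large that $L$ has nonnegative coefficients, all positive in large degrees.

Take a large $m\ge\max(\deg N,\deg G)$. Let $L'$ be the part of $L$ in degrees at most $m$, and $U$ the part of $L'G$ in degrees greater than $m$. Then $N=(1-L')(1-G)-U$. The matrix
\[
D=\begin{pmatrix}G&t\cdot1\\ t^{-1}U&L'\end{pmatrix}
\]
has entries in $t\kk_+[t]$. Its graph is strongly connected, since that of $G$ is and $U$ has no zero row. Pivoting on the block $-t\cdot1$ shows that $1-D$ has determinant $f$ and the same cokernel as $N$ over $\kk[t,t^{-1}]$. So $D^\sharp$ is primitive and shift equivalent to $A$.
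\end{proof}

\section{From one letter to many}\label{sec_many}

Fix a TQFT satisfying (P1) and (P2). Let $\Omega=\Sigma^\Z$, with the shift $\sigma$. For $\xi\in\Omega$ write $\xi[i,j)=\xi_i\cdots\xi_{j-1}$. Denote by $\omega^\infty$ the periodic sequence with a copy of $\omega$ starting at position $0$.

\subsection{Long words act almost with rank one}

The next statement is a version, for possibly singular matrices, of results in~\cite{BG,KP}.

\begin{prop}\label{prop_dom}
There are continuous functions on $\Omega$, a real column $x$, a real row $y$ and a scalar $\phi>0$, such that
\[
y(\xi)x(\xi)=1,\qquad A_{\xi_0}x(\sigma\xi)=\phi(\xi)x(\xi),\qquad y(\xi)A_{\xi_0}=\phi(\xi)y(\sigma\xi).
\]
Put $\phi_n(\xi)=\phi(\xi)\cdots\phi(\sigma^{n-1}\xi)$. Then $\phi_{|\omega|}(\omega^\infty)=\lambda(\omega)$ and $\phi_n(\xi)\asymp\lambda(\xi[0,n))$. Moreover, for some $\eta<1$ and uniformly in $\xi$,
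\begin{equation}\label{eq_dom}
A_{\xi[0,n)}=\phi_n(\xi)\big(x(\xi)\,y(\sigma^n\xi)+O(\eta^n)\big).
\end{equation}
\end{prop}

\begin{proof}
Let $W$ be a finite-dimensional real representation of $\Sigma^*$. Suppose that the spectral radius of $W_\omega$ is at most $h(\omega)>0$, where $h(uv)\asymp h(u)h(v)$. If $W$ is irreducible, the trace form on the algebra spanned by the $W_u$ is nondegenerate. Hence $\|W_\omega\|\le C\max_u|\tr W_{\omega u}|$, with $u$ in a fixed finite set, and this is $O(h(\omega))$. In general, put $W$ in block triangular form. Each block of $W_\omega$ is a sum of $O(|\omega|^{\dim W})$ products in which fewer than $\dim W$ letters contribute off-diagonal blocks. So $\|W_\omega\|=O(|\omega|^{\dim W}h(\omega))$.

Apply this to $A$ with $h=\lambda$, and to $\Lambda^2A$ with $h(\omega)=\theta^{|\omega|}\lambda(\omega)^2$. Fix $\eta\in(\theta,1)$. For $|\omega|=n$ the two largest singular values of $A_\omega$ then satisfy
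\begin{equation}\label{eq_sing}
\lambda(\omega)\le s_1(\omega)\le Cn^d\lambda(\omega),\qquad s_2(\omega)\le C\eta^n\lambda(\omega).
\end{equation}
Write $A_\omega=s_1(\omega)x_\omega y_\omega+O(s_2(\omega))$, with unit singular vectors $x_\omega,y_\omega$. For a letter $a$, the vector $s_1(\omega a)x_{\omega a}=A_\omega A_ay_{\omega a}^T$ is within $O(s_2(\omega))$ of the line $\R x_\omega$. By \eqref{eq_sing} and (P2), the lines $\R x_\omega$ and $\R x_{\omega a}$ are at distance $O(\eta^n)$. The same holds for $\R y_\omega$ and $\R y_{a\omega}$. Thus $\R x_{\xi[0,n)}$ and $\R y_{\xi[-n,0)}$ converge uniformly, at rate $O(\eta^n)$, to lines depending continuously on $\xi$.

For $u=\xi[-n,0)$ and $v=\xi[0,n)$ we have
\[
\lambda(uv)\le\|A_uA_v\|\le s_1(u)s_1(v)\big(|y_ux_v|+O(\eta^n)\big).
\]
So $|y_ux_v|\ge cn^{-2d}$ for large $n$, and the two limit lines pair nontrivially. Since $\Omega$ is compact and totally disconnected, they have continuous generators $x,y$ with $yx=1$. We obtain \eqref{eq_dom} with some scalar $\psi_n(\xi)$ in place of $\phi_n(\xi)$, where $|\psi_n(\xi)|\asymp s_1(\xi[0,n))$.

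Multiply the identity $A_{\xi[0,n+1)}=A_{\xi_0}A_{\xi[1,n+1)}$ on the right by $x(\sigma^{n+1}\xi)$. This gives
\[
A_{\xi_0}x(\sigma\xi)=\frac{\psi_{n+1}(\xi)}{\psi_n(\sigma\xi)}\,x(\xi)+O(\eta^n),
\]
where the ratio is bounded and has modulus at least $cn^{-d}$. Hence $A_{\xi_0}x(\sigma\xi)=\phi(\xi)x(\xi)$ with $\phi$ continuous and nowhere zero. Symmetrically, $y(\xi)A_{\xi_0}$ is a multiple of $y(\sigma\xi)$, and pairing with $x(\sigma\xi)$ shows that the multiple is $\phi(\xi)$. Now $\phi_n(\xi)=y(\xi)A_{\xi[0,n)}x(\sigma^n\xi)=\psi_n(\xi)(1+O(\eta^n))$, which proves \eqref{eq_dom}.

Applied to powers of $\omega$, formula \eqref{eq_dom} shows that $\phi_{|\omega|}(\omega^\infty)$ is the leading eigenvalue $\lambda(\omega)$. Also $|\phi_n(\xi)|\asymp\|A_\omega\|$ for every $\xi$ with $\xi[0,n)=\omega$, so $|\phi_n(\xi)|\asymp\lambda(\omega)$.

The sign of $\phi$ depends on finitely many coordinates, so it labels the edges of a de Bruijn graph. Its product along any closed path is the sign of some $\lambda(\omega)$, that is, $+1$. The graph is strongly connected, so this sign equals $\epsilon(\xi)\epsilon(\sigma\xi)$ for a locally constant $\epsilon=\pm1$. Multiplying $x$ and $y$ by $\epsilon$ makes $\phi$ positive.
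\end{proof}

\subsection{Positive factorizations}

A \emph{positive factorization at} $\xi$ is a triple $(n,P,Q)$, where $n\ge0$ and $P,Q$ are matrices over $\kk$ with
\[
A_{\xi[0,n)}=PQ,\qquad y(\xi)P>0,\qquad Q\,x(\sigma^n\xi)>0 .
\]
The same triple is a positive factorization on a clopen neighborhood of $\xi$. Formula \eqref{eq_dom} and compactness give the following property.
\begin{itemize}
\item[($*$)] Fix finitely many positive factorizations, each on a clopen set. If $(n,P,Q)$ and $(n',P',Q')$ are among them, at $\xi$ and $\sigma^j\xi$ respectively, then $QA_{\xi[n,j)}P'>0$ once $j$ exceeds a constant.
\end{itemize}

\begin{lemma}\label{lem_fact}
There is a positive factorization at every $\xi$. For $\kk=\R$ it can be taken of the form $(0,g^{-1},g)$.
\end{lemma}

\begin{proof}
The group $GL_d(\R)$ acts transitively on pairs $(x,y)$ with $yx=1$, which settles the real case. Let $\kk=\Z$.

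Suppose that $\phi_n(\xi)$ is bounded. By \eqref{eq_dom} the $2\times2$ minors of $A_{\xi[0,n)}$ tend to zero, so they vanish for large $n$. Then $A_{\xi[0,n)}=PQ$ with an integer column $P$ and an integer row $Q$. The numbers $y(\xi)P$ and $Qx(\sigma^n\xi)$ have product $\phi_n(\xi)>0$, and we may change both signs.

Otherwise, pass to a subsequence along which $\phi_n(\xi)\to\infty$ and $\sigma^n\xi\to\xi'$. We argue as in Lind's realization of Perron numbers~\cite{Li}. Choose finitely many integer columns $v_i$ with $y(\xi)v_i>0$ that generate $\Z^d$ as a group and span a cone with $x(\xi)$ in its interior. Choose integer rows $w_j$ with $w_jx(\xi')>0$ in the same way for $y(\xi')$. Then $x(\xi)y(\xi')=\sum c_{ij}v_iw_j$ with all $c_{ij}>0$. By \eqref{eq_dom},
\[
A_{\xi[0,n)}-\sum_{i,j}\lfloor\phi_n(\xi)c_{ij}\rfloor\,v_iw_j
\]
is an integer matrix of norm $o(\phi_n(\xi))$. It is therefore an integer combination of the $v_iw_j$ with coefficients $o(\phi_n(\xi))$. For large $n$ we get $A_{\xi[0,n)}=\sum k_{ij}v_iw_j$ with positive integers $k_{ij}$, and $w_jx(\sigma^n\xi)>0$. Let $P$ have columns $k_{ij}v_i$ and $Q$ have rows $w_j$, both indexed by pairs $(i,j)$.
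\end{proof}

\subsection{The automaton and its circle evaluation}\label{subsec_aut}

Assume also (T). We make three choices, in order.

\vspace{0.1in}

{\it Factorizations.} By Lemma~\ref{lem_fact} and compactness, choose a positive factorization at each $\xi$, locally constant in $\xi$. Choose $n_0\ge2$ larger than all the lengths $n$ that occur, and such that ($*$) holds for these factorizations when $j\ge n_0$.

\vspace{0.1in}

{\it Markers.} The marker lemma~\cite[Lemma 10.1.8]{LM} gives a clopen set $Z\subset\Omega$ with the following properties, where a position $i$ is called a \emph{marker} of $\xi$ if $\sigma^i\xi\in Z$.
\begin{itemize}
\item Distinct markers are at distance at least $n_0$.
\item If there is no marker in $(i-n_0,i+n_0)$, then $\xi$ has a period less than $n_0$ on $[i-n_0,i+n_0]$.
\end{itemize}
Two consecutive windows of this kind overlap in $2n_0$ letters, so they have the same least period by the Fine--Wilf theorem. Hence if $i<j$ are consecutive markers, possibly $\pm\infty$, and $j-i\ge2n_0$, then $\xi$ agrees on $[i,j]$ with a shift of $w^\infty$ for a unique Lyndon word $w$ with $|w|<n_0$.

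\vspace{0.1in}

{\it Periodic stretches.} For each Lyndon word $w$ with $|w|<n_0$, apply Proposition~\ref{prop_se} to $A_w$. We get a primitive matrix $C_w$ and $\ell,P_w,Q_w$ as in \eqref{eq_se}. The vectors $y(w^\infty)P_w$ and $Q_wx(w^\infty)$ are left and right eigenvectors of $C_w$ for its leading eigenvalue, and their product is $\lambda(w)^\ell>0$. After changing the signs of $P_w,Q_w$ if necessary, both are positive. So $(\ell|w|,P_w,Q_w)$ is a positive factorization on a clopen neighborhood $U_w$ of $w^\infty$.

Choose $m\ge n_0$, larger than all $\ell|w|$, such that every sequence agreeing with $w^\infty$ on $[-m,m]$ lies in $U_w$, and such that ($*$) holds for $j\ge m$ for all factorizations chosen so far.

\vspace{0.1in}

Call $i$ a \emph{$w$-cut} of $\xi$ if there is no marker in $(i-m,i+m)$ and $\sigma^i\xi$ agrees with $w^\infty$ on $[-m,m]$. A \emph{cut} is a marker or a $w$-cut for some $w$. The cuts strictly between consecutive markers $i<j$ are the elements of $[i+m,j-m]$ in one residue class modulo $|w|$. In particular, consecutive cuts are at distance less than $2m+n_0$.

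Each cut $i$ carries a positive factorization $(n_i,P_i,Q_i)$ at $\sigma^i\xi$: the one chosen first if $i$ is a marker, and $(\ell|w|,P_w,Q_w)$ if $i$ is a $w$-cut. For consecutive cuts $i<j$ put
\begin{equation}\label{eq_trans}
M_{ij}=\begin{cases}C_w&\text{if $i$ and $j$ are $w$-cuts},\\ Q_i\,A_{\xi[i+n_i,j)}\,P_j&\text{if $i$ or $j$ is a marker}.\end{cases}
\end{equation}
In the second case $M_{ij}>0$, by the choice of $n_0$ and $m$. For arbitrary cuts $i\le j$, let $M_{ij}$ be the product of these matrices from $i$ to $j$. Then
\begin{equation}\label{eq_tel}
P_iM_{ij}=A_{\xi[i,j)}P_j .
\end{equation}
Indeed, for consecutive cuts this follows from $P_wC_w=A_wP_w$ or from $P_iQ_i=A_{\xi[i,i+n_i)}$.

For any position $i$, let $d_i$ be the number of columns of $P_j$, where $j$ is the first cut with $j\ge i$. Define a $d_i\times d_{i+1}$ matrix $M_i$ to be the matrix \eqref{eq_trans} leading to the next cut if $i$ is a cut, and the identity otherwise. The rules are local and commute with the shift. So there is $r\ge2m+n_0$ such that the \emph{window} $u=\xi[i-r,i+r)$ determines $d_i=d(u)$, $M_i=M(u)$, and the relative position and factorization of the first cut $j\ge i$.

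The automaton has states $(u,k)$, with $u\in\Sigma^{2r}$ and $1\le k\le d(u)$. Whenever $u=\xi[-r,r)$ and $u'=\xi[1-r,1+r)$ for some $\xi$, the block of $B_{\xi_0}$ from $u$ to $u'$ is $M(u)$. All other blocks are zero.

\begin{proof}[Proof of Theorem~\ref{thm_main}(a)]
Let $|\omega|=n$ and $\xi=\omega^\infty$. The windows along a closed path labelled by a power of $\omega$ are those of $\xi$. So all closed paths of $B_\omega$ lie in one diagonal block, equal to $M_0\cdots M_{n-1}$. We show that this block is primitive and has trace $\tr A_\omega$.

If $\xi$ has no markers, then $\omega$ is a rotation of $w^k$ for one of our Lyndon words. The block is $C_w^k$, and its trace is $\tr A_w^k=\tr A_\omega$.

If $\xi$ has a marker $i$, the block is a cyclic rearrangement of the product $M_{i,i+n}$. One factor is positive and no factor has a zero row or column, so the block is positive. Use \eqref{eq_trans} for the first factor of $M_{i,i+n}$ and \eqref{eq_tel} for the rest to get
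\[
M_{i,i+n}=Q_iA_{\xi[i+n_i,i+n)}P_i .
\]
Its trace is that of $P_iQ_iA_{\xi[i+n_i,i+n)}=A_{\xi[i,i+n)}$, which is $\tr A_\omega$.
\end{proof}

\subsection{Adding the interval evaluation}

\begin{proof}[Proof of Theorem~\ref{thm_main}(b)]
By Proposition~\ref{prop_dom} and the lower bound on $\alphai$, the product $px(\xi)\cdot y(\sigma^n\xi)q$ is bounded below by a positive constant for large $n$. The pairs $(\xi,\sigma^n\xi)$ become dense in $\Omega^2$ as $n\to\infty$. After replacing $(p,q)$ by $(-p,-q)$ if necessary, $px$ and $yq$ are therefore positive on $\Omega$.

Take a large $L\ge r$ and a word $\omega=\xi[0,n)$ with $n\ge2L$. Let $i$ be the first cut with $i\ge L$, and $j$ the first with $j\ge n-L$. Then $M_{ij}=M_L\cdots M_{n-L-1}$, and \eqref{eq_tel} gives
\begin{equation}\label{eq_int}
\alphai(\omega)=\big(pA_{\xi[0,i)}P_i\big)\;M_L\cdots M_{n-L-1}\;\big(Q_jA_{\xi[j+n_j,n)}q\big).
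\end{equation}
By \eqref{eq_dom}, both outer vectors are positive if $L$ is large enough, uniformly in $\omega$. The first depends only on the first $L+r$ letters of $\omega$, and the second only on the last $L+r$ letters.

For each word $v$ of length $L+r$, attach two chains of new states to the automaton.
\begin{itemize}
\item The first starts at an initial state of weight $1$, reads the first $L$ letters of $v$, and ends at the states whose window is the last $2r$ letters of $v$. The weights on its last edges are the entries of the first vector in \eqref{eq_int}.
\item The second starts at the states whose window is the first $2r$ letters of $v$, reads the last $L$ letters of $v$, and ends at a final state of weight $1$. The weights on its first edges are the entries of the second vector.
\end{itemize}
An accepting path labelled $\omega$ must follow the windows of $\omega$, so the total weight of such paths is \eqref{eq_int}. For each word of length less than $2L$ with $\alphai(\omega)>0$, add a separate chain accepting it with that weight. No new state lies on a closed path, so the circle evaluation and primitivity are unchanged.
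\end{proof}

Since the outer vectors in \eqref{eq_int} are positive, every state of this automaton lies on an accepting path.

\begin{remark}
In~\cite{IK2} a rational series $\alphai$ is extended to a TQFT by the trace series $\alphai^{\tr}$ of its minimal linear realization. Any other rational circle evaluation differs from $\alphai^{\tr}$ by the trace of a symmetric Frobenius algebra $\mcK$. For an automaton realizing $\alphai$, this algebra records the eigenvalues that were added to achieve positivity. If the minimal realization satisfies the conditions of Theorem~\ref{thm_main}(b), no nonzero eigenvalues need to be added, and $\dim\mcK\le1$.
\end{remark}

\section{Positive entries and further remarks}\label{sec_pos}

{\it Matrices with positive entries.} The automata built above have many zero entries. Over $\R$ these can be removed by a rank one perturbation, and its effect on circles is controlled by the interval evaluation.

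\begin{lemma}\label{lem_open}
Among real TQFTs of a given size, those that satisfy (P1), (P2), $\alphac>0$, $\alphai>0$ and $\alphai\asymp\lambda$ form an open set.
\end{lemma}

\begin{proof}
Start with such a TQFT. As before, we may assume that $px$ and $yq$ are positive. Lemma~\ref{lem_fact} and \eqref{eq_dom} give a locally constant $g:\Omega\to GL_d(\R)$ and an integer $n_0$ such that
\[
g(\xi)A_{\xi[0,n)}g(\sigma^n\xi)^{-1}>0,\qquad pA_{\xi[0,n)}g(\sigma^n\xi)^{-1}>0,\qquad g(\xi)A_{\xi[0,n)}q>0
\]
for all $\xi$ and $n_0\le n<2n_0$. These are finitely many strict inequalities. They hold for all nearby TQFTs, as does positivity of $\alphac$ and $\alphai$ on words shorter than $2n_0$.

For a nearby TQFT, cut long words into blocks with lengths in $[n_0,2n_0)$. This shows that $\alphac>0$ and $\alphai>0$. Lemma~\ref{lem_rect} gives $\alphai(\omega)\asymp\|A_\omega\|$, exponential decay of $\|\Lambda^2A_\omega\|/\|A_\omega\|^2$, and $\|A_{uv}\|\asymp\|A_u\|\,\|A_v\|$ for $|u|,|v|\ge n_0$. The last estimate extends to the case of one short word by moving a block across from the long one. As in Section~\ref{subsec_nec}, the spectral radius of $A_\omega$ is comparable to its norm and the gap in (P1) holds. The leading eigenvalue is positive because all $\alphac(\omega^k)$ are.
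\end{proof}

\begin{theorem}\label{thm_pos}
The circle evaluation $\alphac$ of a real TQFT is afforded by matrices with positive entries if and only if it satisfies (P1), (P2) and $\alphac>0$.
\end{theorem}

\begin{proof}
Positive matrices form a primitive automaton, so the conditions are necessary. Conversely, Theorem~\ref{thm_main}(a) gives a primitive automaton $(B_a)$ with circle evaluation $\alphac$. Let $e$ be the column of ones, and put
\[
A'_a=B_a-\epsilon\,ee^T,\qquad H=1-\delta\sum_aA'_a,\qquad p=e^TH,\qquad q=He .
\]
For $\epsilon=\delta=0$ this TQFT has the properties in Lemma~\ref{lem_open}, by Section~\ref{subsec_nec}. Fix small $\epsilon,\delta>0$ for which it still has them and $\delta\|\sum_aA'_a\|<1$. By Theorem~\ref{thm_main}(b), its evaluations are those of an automaton $(B'_a,p',q')$ in which every state lies on an accepting path.

The matrices $\sum_aB'_a$ and $\sum_aA'_a$ have the same traces of powers, hence the same spectral radius. So $K=\sum_{k\ge0}\delta^k(\sum_aB'_a)^k$ converges, and the vectors $p''=p'K$ and $q''=Kq'$ are positive. Expanding both series gives
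\[
p''B'_\omega q''=pH^{-1}A'_\omega H^{-1}q=e^TA'_\omega e
\]
for every word $\omega$, including the empty one.

The matrices $B''_a=B'_a+\epsilon\,q''p''$ are positive. Expand $\tr B''_\omega$ according to the set of letters at which the rank one term is chosen. The empty set contributes $\tr B'_\omega=\tr A'_\omega$. A set of $k\ge1$ letters contributes $\epsilon^k\prod_up''B'_uq''$, where $u$ runs over the $k$ arcs of the circle between them. This is term by term the expansion for $A'_a+\epsilon\,ee^T=B_a$. Hence $\tr B''_\omega=\alphac(\omega)$.
\end{proof}

\begin{remark}
For invertible matrices, (P1) implies domination by a theorem of Kassel and Potrie~\cite{KP}, and domination implies (P2). So (P2) can be omitted from both theorems in that case.
\end{remark}

\vspace{0.1in}

{\it Effectiveness.} The construction in Section~\ref{subsec_aut} uses (T) only for the powers of finitely many words. The criterion can also be decided.

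\begin{corollary}
Given integer matrices known to satisfy (P1) and (P2), one can decide whether their circle evaluation counts closed paths in an automaton, and find such an automaton if it exists.
\end{corollary}

\begin{proof}
Every automaton satisfies (T), and equality of rational series is decidable~\cite{BR}. Search in parallel for a violation of (T) and for an automaton. By Theorem~\ref{thm_main} exactly one search succeeds.
\end{proof}

\vspace{0.1in}

{\it Non-primitive automata.} A single nonnegative matrix is assembled from primitive pieces, so Theorem~\ref{thm_one} governs all nonzero spectra. With several letters the decomposition of $B_\omega$ can vary with $\omega$, even when the automaton is strongly connected. Our results do not describe the circle evaluations of such automata.

\end{document}
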